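\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bt}{b_1^{(2)}}
\newcommand{\rchi}{\overline{\chi}}
\DeclareMathOperator{\Tor}{Tor}

\title{The Hanna Neumann inequality in Linnell's class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which torsion-free groups in Linnell's class $\cC$ satisfy the Hanna Neumann inequality for first $L^2$-Betti numbers, and draw two consequences. We show that every torsion-free virtually compact special group with the Howson property satisfies the Strengthened Hanna Neumann Conjecture. We also prove a conjecture of Fisher and Morales on relatively hyperbolic groups with abelian hierarchies.
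\end{abstract}

\maketitle

\section{Introduction}

This article contains two results on intersections of subgroups, together with the theorem from which both follow. A group is \emph{Howson} if any two finitely generated subgroups have finitely generated intersection. For a group $H$ that virtually has a finite classifying space, put $\rchi(H)=\max\{-\chi(H),0\}$. A group $G$ satisfies the \emph{Strengthened Hanna Neumann Conjecture} if, for all finitely generated $U,V\leqslant G$, the terms below are defined and
\[
\sum_{UgV\in U\backslash G/V}\rchi(U\cap gVg^{-1})\leqslant \rchi(U)\,\rchi(V).
\]
For free groups this is the theorem of Friedman \cite{Fri15} and Mineyev \cite{Min12}. It was extended to surface groups by Antol\'in--Jaikin-Zapirain \cite{AJZ22} and to hyperbolic limit groups by Brown--Kharlampovich \cite{BK23}. Fisher--Morales \cite{FM23} proved it for all limit groups, and for those graphs of free groups with cyclic edge groups that are hyperbolic relative to virtually abelian subgroups. For locally quasi-convex subgroups of hyperbolic groups, Lazarovich--Munro \cite{LM26} give rank bounds that depend on the ambient group.

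Our first result says that, among virtually compact special groups, the Howson property is all that is needed.

\begin{theorem}\label{special}
Every torsion-free virtually compact special group that is Howson satisfies the Strengthened Hanna Neumann Conjecture.
\end{theorem}

The second result concerns hierarchies. A group has a \emph{finite abelian hierarchy} if it can be built from the trivial group in finitely many steps, each of which is a passage to a finite-index overgroup, or an amalgamated product or HNN extension over a finitely generated free abelian group. Let $\cU(G)$ be the algebra of operators affiliated to $G$. A subgroup $H\leqslant G$ is \emph{$L^2$-independent} if the kernel of $H_1(H;\cU(G))\to H_1(G;\cU(G))$ has dimension zero, and $G$ is \emph{$L^2$-Hall} if each finitely generated subgroup is $L^2$-independent in a subgroup of finite index. The following is \cite[Conjecture 1.3]{FM23}.

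\begin{theorem}\label{hierarchy}
Let $G$ be a torsion-free group that has a finite abelian hierarchy and is hyperbolic relative to virtually abelian subgroups. Then $G$ is $L^2$-Hall and satisfies the Strengthened Hanna Neumann Conjecture.
\end{theorem}

We take our strategy from Kielak--Linton \cite{KL24}. Linnell's class $\cC$ is generated by the free groups under directed unions and extensions with elementary amenable quotient. Kielak and Linton showed that $\cC$ is closed under free products, used this to place all three-manifold groups in $\cC$, and then applied a theorem valid throughout the class. The groups above also lie in $\cC$, and the theorem we apply to them is the following. All groups in this article are countable.

\begin{theorem}\label{main}
For a torsion-free group $G\in\cC$, the following are equivalent.
\begin{enumerate}
\item Every subgroup $P\leqslant G$ with $\bt(P)=0$ is amenable.
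\item For all $U,V\leqslant G$ with finite first $L^2$-Betti numbers,
\[
\sum_{UgV\in U\backslash G/V}\bt(U\cap gVg^{-1})\leqslant\bt(U)\,\bt(V).
\]
\end{enumerate}
When they hold, every finitely generated separable subgroup of $G$ is $L^2$-independent in a subgroup of finite index.
\end{theorem}

This in turn comes from a statement that needs no hypothesis on subgroups. Write $\cD(G)$ for the division closure of $\CC G$ in $\cU(G)$.

\begin{theorem}\label{kernel}
Let $G\in\cC$ be torsion-free. For every $H\leqslant G$, the kernel of
\[
H_1(H;\cD(H))\to H_1(G;\cD(G))
\]
is spanned by the images of the spaces $H_1(H\cap P;\cD(H\cap P))$, where $P$ runs over the subgroups of $G$ with $\bt(P)=0$. If $r(H)$ denotes the codimension of this kernel, then
\[
\sum_{UgV\in U\backslash G/V}r(U\cap gVg^{-1})\leqslant r(U)\,r(V)
\]
whenever $r(U)$ and $r(V)$ are finite.
\end{theorem}

The main new ingredient is Proposition \ref{free}, which produces subgroups from homology classes. When $H$ is free, the annihilator of the kernel is an algebra of functions on the Cayley tree of $H$. Each edge determines an ideal of finite codimension in this algebra, and the subgroups we want stabilise the maximal ideals above it.

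Several other ideas are borrowed. The generic twisting in Section \ref{sec:linear} is a version of a device from \cite{AJZ22}, with a forerunner in \cite{Fri15}. Proposition \ref{elliptic} adapts an argument of Jaikin-Zapirain for free groups \cite{JZ24}. Further credits accompany the relevant lemmas.

\section{Linnell's class $\cC$}

We first fix notation, referring to \cite[Chapters 8 and 10]{Luc02} for background. Matrices act on row vectors from the right. We have $\CC G\subseteq\cN(G)\subseteq\ell^2(G)\subseteq\cU(G)$, where $\cN(G)$ is the group von Neumann algebra. Its trace $\tau$ is also defined on products of two elements of $\ell^2(G)$. Finitely many elements of $\cU(G)$ can be moved into $\cN(G)$ by multiplying them, on whichever side we choose, by one invertible element. We call this \emph{clearing denominators}.

For $H\leqslant G$ we have $\cU(H)\subseteq\cU(G)$, and $E_H\colon\cN(G)\to\cN(H)$ denotes the conditional expectation, which restricts Fourier coefficients to $H$. By considering the supports of the bounded operators $(1+xx^*)^{-1}$ and $(1+xx^*)^{-1}x$, one sees that
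\begin{equation}\label{cosets}
\cU(H)\cap\cU(V)g=
\begin{cases}
\cU(H\cap V)h&\text{if }h\in H\cap Vg,\\
0&\text{if }H\cap Vg=\emptyset.
\end{cases}
\end{equation}

\begin{lemma}\label{gram}
Let $\Gamma$ be a group.
\begin{enumerate}
\item Let $C\leqslant\Gamma$ and let $v$ be a matrix over $\cU(\Gamma)$ with $m$ rows. There is a unique projection $p_C(v)\in M_m(\cN(C))$ such that, for $u\in\cU(C)^m$, we have $uv=0$ if and only if $u=u\,p_C(v)$.
\item Let $A,B\leqslant\Gamma$, let $Ag_1B,\dots,Ag_nB$ be distinct double cosets and put $C_k=A\cap g_kBg_k^{-1}$. Let $v_k$ be matrices over $g_k\cU(B)$ and let $u_k$ be row vectors over $\cU(A)$. If $\sum_ku_kv_k=0$, then $u_k=u_k\,p_{C_k}(v_k)$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearing denominators, on the left for the vectors and on the right for the matrices, we may take all entries to be bounded.

For (1), put $X=E_C(vv^*)$. This matrix is positive and $uXu^*=E_C(uv(uv)^*)$. As $E_C$ is faithful, $uv=0$ if and only if $uX=0$. So $p_C(v)$ is the projection onto the kernel of $X$.

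For (2), the entries of $v_lv_k^*$ are supported on $g_lBg_k^{-1}$. This set misses $A$ if $l\neq k$, and meets it in $C_k$ if $l=k$. Multiplying the relation by $v_k^*$ and applying $E_A$ thus gives $u_kE_{C_k}(v_kv_k^*)=0$.
\end{proof}

Call a torsion-free group $G$ an \emph{Atiyah group} if $\cD(G)$ is a division ring. This is the Strong Atiyah Conjecture over $\CC$, and it passes to subgroups and directed unions. It holds for torsion-free groups in $\cC$ \cite{Lin93} and for locally indicable groups \cite{JZLA20}. If $G$ is an Atiyah group, then $\cD(G)$ is closed under $*$, we have $b_n^{(2)}(G)=\dim H_n(G;\cD(G))$, and the following standard facts hold.
\begin{enumerate}
\item[(D1)] If $G_0\leqslant G$ has finite index, then $\cD(G)=\bigoplus\cD(G_0)g$ and $\cU(G)=\bigoplus\cU(G_0)g$, with $g$ running over a transversal.
\item[(D2)] If $G=N\rtimes\langle t\rangle$, then $\cD(G)$ is the left and right Ore localisation of $\bigoplus_i\cD(N)t^i$. Hence it embeds in the skew Laurent series ring $\cD(N)((t))$. If $x$ expands as $\sum x_i$ with $x_i\in\cD(N)t^i$, we call the $x_i$ the \emph{terms} of $x$.
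\item[(D3)] If $G$ is a directed union of groups $G_i$, then $\cD(G)=\bigcup\cD(G_i)$.
\end{enumerate}

Elementary amenable groups are generated by $\Z$ and the finite groups under extensions and directed unions. So $\cC$ is generated by the free groups of finite rank under three operations: finite extensions, extensions with quotient $\Z$, and directed unions. This is what we mean by \emph{induction on $\cC$}. It shows, for instance, that a non-amenable group in $\cC$ contains a free group of rank two.

\begin{lemma}\label{descent}
Let $G\in\cC$ be torsion-free and let $M$ be a $\CC G$-module. Every element of $\Tor_n^{\CC G}(\cD(G),M)$ is a non-zero scalar multiple of the image of an element of $\Tor_n^{\CC F}(\cD(F),M)$, for some free subgroup $F\leqslant G$ of finite rank.
\end{lemma}

\begin{proof}
Write $T(H)=\Tor_n^{\CC H}(\cD(H),M)$ and use induction on $\cC$. In the situation of (D1), the map $T(G_0)\to T(G)$ is bijective by Shapiro's lemma. In that of (D2), put $R=\bigoplus_i\cD(N)t^i$. Shapiro's lemma and the flatness of Ore localisations give $T(G)=\cD(G)\otimes_RT(N)$, and each element of this module has the form $a^{-1}\otimes z$. In that of (D3), $T(G)$ is the direct limit of the $T(G_i)$.
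\end{proof}

In particular $b_n^{(2)}(G)=0$ for $n\geqslant2$. Therefore $\rchi(G)=\bt(G)$ whenever a torsion-free group $G\in\cC$ virtually has a finite classifying space.

We shall also need wreath products, which may lie outside $\cC$.

\begin{lemma}\label{atiyah}
Suppose that $\Gamma$ has a free abelian normal subgroup with torsion-free quotient in $\cC$. Then $\Gamma$ is an Atiyah group.
\end{lemma}

\begin{proof}
We show by induction on $G\in\cC$ that the conclusion holds whenever the quotient $K$ is torsion-free and virtually embeds in $G$. If $G$ is free, then $K$ is free by the Stallings--Swan theorem, and $\Gamma$ is locally indicable. Finite extensions of $G$ give nothing new. For a directed union, apply the inductive hypothesis to the finitely generated subgroups of $K$.

Let $G=N\rtimes\Z$, and let $K_0\leqslant G$ be normal of finite index in $K$. The intersection $K_1$ of the finitely many $K$-conjugates of $K_0\cap N$ has virtually abelian quotient $K/K_1$. By induction, the preimage in $\Gamma$ of each finite subgroup of $K/K_1$ is an Atiyah group. We conclude by Linnell's extension theorem: a torsion-free group that maps onto an elementary amenable group is an Atiyah group if the preimages of all finite subgroups are \cite{Lin93}, \cite[Section 2]{LS07}.
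\end{proof}

The next lemma repackages the induction used by Dicks--Herbera--S\'anchez \cite{DHS04} to prove Hughes' theorem. We give a proof of the form we need.

\begin{lemma}\label{complexity}
Let $\Gamma$ be locally indicable. Let $\mathcal S\subseteq\cD(\Gamma)$ contain $\CC$ and be invariant under left and right multiplication by $\Gamma$. Suppose that, for every subgroup $H=N\rtimes\langle t\rangle$, an element of $\cD(H)$ lies in $\mathcal S$ whenever all its terms do. Then $\mathcal S=\cD(\Gamma)$.
\end{lemma}

\begin{proof}
Define \emph{expressions} recursively as finite formal sums of \emph{monomials} $\lambda g_0a_1^{-1}g_1\cdots a_k^{-1}g_k$. Here $k\geqslant0$, $\lambda\in\CC$, $g_i\in\Gamma$, and the $a_i$ are expressions with non-zero value. Every element of $\cD(\Gamma)$ is the value of an expression. Assign ordinal weights, using natural sums and products: the weight $w$ of an expression is the sum of the weights of its monomials, and the monomial above has weight $\prod_i\omega^{\omega^{w(a_i)}}$. The ordinals below $\omega^\gamma$ are closed under sums, and those below $\omega^{\omega^\gamma}$ are also closed under products.

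Suppose that all group elements in an expression lie in a subgroup $H$ with an epimorphism $\varphi\colon H\to\Z$. A monomial is \emph{homogeneous}, of degree $\sum\varphi(g_i)-\sum\deg a_i$, if all the $a_i$ are homogeneous. An expression is homogeneous if its monomials are homogeneous of one degree; its value then has at most one non-zero term.

We claim that every term of the value of an inhomogeneous expression has an expression of smaller weight. Argue by induction on the structure of the expression. If $a$ is inhomogeneous, each term of $a^{-1}$ is a polynomial in the terms of $a$ and the inverse of the lowest non-zero one, and so has weight below $\omega^{\omega^{w(a)}}$. Each term of an inhomogeneous monomial is then a finite sum of products of smaller weight, and the weight of a monomial is a power of $\omega$. Finally, in each degree of an inhomogeneous sum, some monomial contributes either nothing or something of smaller weight. This proves the claim.

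We now show by induction on weight that every value lies in $\mathcal S$. A non-empty expression determines a finite connected graph with a start vertex, an end vertex and edges labelled in $\Gamma$. For a monomial, concatenate edges labelled $g_0,\dots,g_k$ with the graphs of the $a_i$, these being traversed from end to start. For a sum, identify all the start vertices and identify all the end vertices. Given a map $f$ from the vertices to $\Gamma$, replace the label $g$ of each edge from $x$ to $y$ by $f(x)gf(y)^{-1}$. This preserves the weight, and multiplies the value on the left and right by elements of $\Gamma$. So we may assume that the labels on a spanning tree are trivial.

Let $H$ be generated by the labels. If $H=1$, the value lies in $\CC$. Otherwise there is an epimorphism $\varphi\colon H\to\Z$. If the expression were homogeneous, applying $\varphi$ to the labels would give a coboundary vanishing on a spanning tree, forcing $\varphi=0$. Hence the claim applies. All terms lie in $\mathcal S$ by induction, and so does the value.
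\end{proof}

\begin{proposition}\label{intersection}
If $\Gamma$ is as in Lemma \ref{atiyah} and $V\leqslant\Gamma$, then $\cD(\Gamma)\cap\cU(V)=\cD(V)$.
\end{proposition}

\begin{proof}
Call $x\in\cD(\Gamma)$ \emph{good} if $x\in\cU(V)g$ implies $x\in\cD(V)g$, for all $V\leqslant\Gamma$ and $g\in\Gamma$. Scalars are good, and goodness is preserved by multiplication by $\Gamma$ on either side.

Let $H=N\rtimes\langle t\rangle\leqslant\Gamma$, and suppose that the terms $x_i$ of $x\in\cD(H)$ are good. We claim that $x$ is good. By \eqref{cosets}, after translating $x$ by an element of $H$, it suffices to show that $x\in\cD(V)$ when $V\leqslant H$ and $x\in\cU(V)$.

Let $L$ be the free abelian group on $H/V$, and let $y\in L\rtimes H$ be the generator given by the trivial coset. Then $y$ centralises $V$, and $H\cap yHy^{-1}=V$. Write $x=a^{-1}b=cd^{-1}$ with $a,b,c,d\in R=\bigoplus_i\cD(N)t^i$. Since $xy=yx$, we have $byd=ayc$ in $\bigoplus_i\cU(LN)t^i$; this sum is direct by Lemma \ref{gram}. Reading the equation in $\cU(LN)((t))$, we see that the series $\sum x_i$ commutes with $y$. Hence so does each $x_i$, which gives
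\[
x_i\in\cU(H)\cap y\,\cU(H)y^{-1}=\cU(V).
\]

If $V\leqslant N$, then $x=x_0$ and we are done. Otherwise $V=(V\cap N)\rtimes\langle s\rangle$, with $s$ of positive degree. By \eqref{cosets} and goodness, every $x_i$ lies in $R_V=\bigoplus_j\cD(V\cap N)s^j$. Now $R$ is a free left $R_V$-module with a homogeneous basis. Comparing coordinates in $(\sum x_i)d=c$ gives $xd'=c'$ for some $c',d'\in R_V$ with $d'\neq0$. So $x\in\cD(V)$, as claimed.

We finish by induction on the quotient in $\cC$. If it is free, then $\Gamma$ is locally indicable and Lemma \ref{complexity} applies. The claim deals with extensions by $\Z$, and (D3) with directed unions. For a finite extension, the components of $x\in\cU(V)$ in the decomposition (D1) again lie in $\cU(V)$, by (D1) applied to $V$. They are good by induction, so $x\in\cD(V)$.
\end{proof}

\section{An inequality for vector spaces}\label{sec:linear}

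In this section $G\in\cC$ is torsion-free and $V\leqslant G$. Let $v$ be a matrix over $\cD(G)$ with $m$ rows. Let $\Lambda$ be the free abelian group on $G/V\times\{1,\dots,m\}$ and put $\Gamma=\Lambda\rtimes G$. This is an Atiyah group by Lemma \ref{atiyah}. The generators $y_j=(V,j)$ of $\Lambda$ commute with $\cU(V)$. Form the block matrix
\[
\hat v=(\,y_1v\mid\dots\mid y_mv\,).
\]

\begin{proposition}\label{twist}
The left kernel of $\hat v$ in $\cU(\Gamma)^m$ is $\cU(\Gamma)^mp_V(v)$. Moreover, $p_V(v)$ has entries in $\cD(V)$.
\end{proposition}

\begin{proof}
Put $p=p_V(v)$ and $\Gamma_j=\langle G,y_1,\dots,y_j\rangle$. Let $K_j$ be the left kernel of the first $j$ blocks, so that $K_j\supseteq\cU(\Gamma)^mp$. By Gaussian elimination, $K_j$ has a basis of vectors over $\cD(\Gamma_j)$.

Suppose that $j<m$ and $K_j\neq\cU(\Gamma)^mp$. Then some basis vector $u$ satisfies $u\neq up$. We have $\Gamma_j\cap y_{j+1}Gy_{j+1}^{-1}=V$ and $p_V(y_{j+1}v)=p$. Lemma \ref{gram}(2), with $A=\Gamma_j$ and $B=G$, therefore gives $uy_{j+1}v\neq0$. So $K_{j+1}$ has smaller rank than $K_j$. Since $K_0$ has rank $m$, it follows that $K_m=\cU(\Gamma)^mp$.

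Let the rows of a matrix $Y$ over $\cD(\Gamma)$ be a basis of $K_m$. The projection $Y^*(YY^*)^{-1}Y$ has the same row space as $p$, so it equals $p$. Thus the entries of $p$ lie in $\cD(\Gamma)\cap\cU(V)$, which is $\cD(V)$ by Proposition \ref{intersection}.
\end{proof}

\begin{corollary}\label{disjoint}
If the rows of $v$ are linearly independent over $\cD(V)$, then $p_V(v)=0$ and $\hat v$ has zero left kernel.
\end{corollary}

\begin{proof}
The rows of $p_V(v)$ are $\cD(V)$-linear relations among those of $v$.
\end{proof}

\begin{theorem}\label{linear}
Let $U,V\leqslant G$ and let $W$ be a left $\cD(G)$-vector space. Let $W_U\subseteq W$ be a $\cD(U)$-subspace of finite dimension $n$, and let $W_V\subseteq W$ be a $\cD(V)$-subspace of finite dimension $m$. Then
\[
\sum_{UgV\in U\backslash G/V}\dim_{\cD(U\cap gVg^{-1})}(W_U\cap gW_V)\leqslant nm.
\]
\end{theorem}

\begin{proof}
We may assume that $W=\cD(G)^b$ with $b$ finite. Let the rows of $v$ be a basis of $W_V$, and form $\Gamma$ and $\hat v$ as above. Take finitely many $g_k$ in distinct double cosets, and put $C_k=U\cap g_kVg_k^{-1}$. Let $w_k$ be a matrix whose rows lie in $W_U\cap g_kW_V$ and are independent over $\cD(C_k)$. We must show that the $w_k$ have at most $nm$ rows in total.

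Write $w_k=x_kv$, with $x_k$ a matrix over $g_k\cD(V)$. The rows of $x_k$ are independent over $\cD(C_k)$, so $p_{C_k}(x_k)=0$ by Corollary \ref{disjoint}. The double cosets $\Lambda Ug_kV$ are distinct, and $\Lambda U\cap g_kVg_k^{-1}=C_k$. By Lemma \ref{gram}(2), the rows of all the $x_k$ together are independent over $\cD(\Lambda U)$. As $\hat v$ has zero left kernel, so are the rows of all the $x_k\hat v$.

The $j$th block of $x_k\hat v$ is
\[
x_ky_jv=(g_ky_jg_k^{-1})\,w_k.
\]
Its rows lie in the $\cD(\Lambda U)$-span of $W_U$, which has dimension at most $n$. There are $m$ blocks, so all the rows lie in one space of dimension at most $nm$.
\end{proof}

\section{Kernels in $L^2$-homology}

Throughout this section $G\in\cC$ is torsion-free. Let $I_G$ be the augmentation ideal of $\CC G$ and put $J(G)=\cD(G)\otimes_{\CC G}I_G$. Then $H_1(G;\cD(G))$ is the kernel of the multiplication map $J(G)\to\cD(G)$. For $H\leqslant G$, let $K(H)$ be the kernel of $J(H)\to J(G)$; this is the kernel in Theorem \ref{kernel}. Call $H$ \emph{elliptic} if $K(H)=H_1(H;\cD(H))$. Any subgroup of a subgroup with $\bt=0$ is elliptic.

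A function $\xi\colon G\to\CC$ is \emph{Dirichlet} if, for every $g\in G$, the sum
\[
c_\xi(g)=\sum_{x\in G}\big(\xi(xg)-\xi(x)\big)x^{-1}
\]
lies in $\ell^2(G)$. In that case $c_\xi$ is a cocycle, so there is a $\cU(G)$-linear map $\lambda_\xi\colon\cU(G)\otimes_{\CC G}I_G\to\cU(G)$ sending $1\otimes(g-1)$ to $c_\xi(g)$. Conversely, any cocycle $c\colon G\to\cN(G)$ equals $c_\xi$ for $\xi(x)=\tau(c(x))$. Bounded Dirichlet functions form an algebra. A Dirichlet function remains Dirichlet after \emph{truncation}, that is, composition with the nearest point projection onto a closed disc.

Our first task is to identify the elliptic subgroups. The argument follows \cite{JZ24}; see also \cite{PT11} for subgroups on which cocycles vanish.

\begin{proposition}\label{elliptic}
Every elliptic subgroup $H$ lies in a subgroup $P\leqslant G$ with $\bt(P)=0$.
\end{proposition}

\begin{proof}
We may assume that there is some $h\in H$ with $h\neq1$. Let $G$ act on $J(G)$ by $g*z=gz+1\otimes(g-1)$, and put $w=(1-h)^{-1}\otimes(h-1)$. For $g\in H$, the element $g*w-w$ comes from $H_1(H;\cD(H))$, and so vanishes. Thus $H$ lies in the stabiliser $P$ of $w$. As $1\otimes(g-1)=-(g-1)w$ for all $g\in P$, the group $P$ is elliptic too.

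Let $I$ be the kernel of the augmentation $\CC[G/P]\to\CC$. We claim that the $\CC G$-linear map $I\to J(G)$ induced by $gP\mapsto g*w$ is injective. Suppose that $\sum a_i(g_i*w)=0$, where $\sum a_i=0$ and the points $g_i*w$ are distinct. By (D3) the same holds over a finitely generated subgroup, so in proving the claim we may take $G$ to be finitely generated.

After clearing denominators on the right, the coordinates $c$ of the cocycle $x\mapsto x*w-w$ take values in $\cN(G)$. The functions $x\mapsto\tau(c(x)g)$, for $g\in G$, are Dirichlet and constant on left cosets of $\langle h\rangle$, and they separate the $g_i$. Truncating and taking polynomials, we find a Dirichlet function $\xi$, constant on these cosets, with $\xi(g_1)=1$ and $\xi(g_i)=0$ for $i\neq1$. Then $c_\xi(h)=0$, so $\lambda_\xi(w)=0$ and $\lambda_\xi(g*w)=c_\xi(g)$. Taking traces gives
\[
0=\sum_i a_i\big(\xi(g_i)-\xi(1)\big)=a_1.
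\]
Likewise every $a_i$ vanishes, which proves the claim.

Let $F\leqslant G$ be free of finite rank. The ring $\cD(F)$ is the universal field of fractions of the fir $\CC F$ \cite{Lin93}. It is thus a universal localisation, and $\Tor_1^{\CC F}(\cD(F),\cD(F))=0$ \cite[Chapter 4]{Sch85}. Since $I$ embeds in a $\cD(F)$-vector space and $\CC F$ has global dimension at most one, we obtain $\Tor_1^{\CC F}(\cD(F),I)=0$. By Lemma \ref{descent}, $\Tor_1^{\CC G}(\cD(G),I)=0$. Hence the map
\[
H_1(P;\cD(G))=\Tor_1^{\CC G}(\cD(G),\CC[G/P])\to H_1(G;\cD(G))
\]
is injective. It is also zero, so $\bt(P)=0$.
\end{proof}

Now let $F$ be free with finite basis $S$. Its Cayley tree has edge set $E=F\times S$, where $e=(x,s)$ runs from $o(e)=x$ to $t(e)=xs$. Let $\chi_e\colon F\to\{0,1\}$ be the indicator function of the side of $e$ that contains $t(e)$. The following is the easy half of the rationality criterion of Connes, Duchamp--Reutenauer \cite{DR97} and Linnell \cite{Lin00}.

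\begin{lemma}\label{finiterank}
If $a\in\cD(F)\cap\cN(F)$, then the operator $z\mapsto\chi_e(za)-(\chi_ez)a$ on $\ell^2(F)$ has finite rank.
\end{lemma}

\begin{proof}
This is clear for elements of $\CC F$, and so for matrices over $\CC F$. In general we can write $a=uA^{-1}v$, with $u$ a row, $v$ a column and $A$ a square matrix, all over $\CC F$. Clearing denominators shows that the $z\in\ell^2(F)$ for which $c=zuA^{-1}$ is square-summable form a dense subspace. On a subspace of finite codimension in it we have
\[
\chi_e(zu)=(\chi_ez)u,\qquad\chi_e(cA)=(\chi_ec)A,\qquad\chi_e(cv)=(\chi_ec)v,
\]
and hence $(\chi_ez)a=(\chi_ec)v=\chi_e(za)$. A bounded operator that has finite rank on a dense subspace has finite rank.
\end{proof}

\begin{proposition}\label{free}
Let $F\leqslant G$ be free of finite rank. Then $K(F)$ is spanned by the images of the spaces $H_1(Q;\cD(Q))$, where $Q$ runs over the subgroups of $F$ that are elliptic in $G$.
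\end{proposition}

\begin{proof}
As $K(F)$ has finite dimension, (D3) lets us assume that $G$ is finitely generated. Identify $\cU(F)\otimes_{\CC F}I_F$ with $\cU(F)^S\supseteq\ell^2(E)$. In a basis of $J(G)$, the natural map $\iota\colon\cU(F)^S\to\cU(G)\otimes_{\CC G}I_G$ is given by a matrix $v$ over $\cD(G)$. By Proposition \ref{twist}, the projection $p=p_F(v)$ has entries in $\cD(F)\cap\cN(F)$. Its rows span $K(F)$. Right multiplication by $p$ is the orthogonal projection $\pi$ of $\ell^2(E)$ onto $Z=\ell^2(E)\cap\ker\iota$.

\emph{Step 1: an algebra of functions.} Put $d\xi(e)=\xi(t(e))-\xi(o(e))$, and let $\langle\cdot,\cdot\rangle$ be the bilinear pairing on $\ell^2(E)$. If $\xi$ is Dirichlet on $G$ and $z\in\ell^2(E)$, then $\tau(\lambda_\xi(\iota z))=\langle z,d\xi\rangle$. After clearing denominators, the coordinate maps of $\cU(G)\otimes_{\CC G}I_G$ and their right translates by $G$ all have the form $\lambda_\xi$. So $z\in Z$ if and only if $\langle z,d\xi\rangle=0$ for every Dirichlet $\xi$. By truncation it is enough to test bounded $\xi$. Since Dirichlet functions are closed under complex conjugation, these $d\xi$ are dense in $Z^\perp$.

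Let $\cA$ be the space of bounded functions $\eta\colon F\to\CC$ with $d\eta\in Z^\perp$. It is $F$-invariant and contains the constant functions and the finitely supported ones. A function lies in $\cA$ if and only if it is the pointwise limit on $F$ of a uniformly bounded sequence of Dirichlet functions $\xi_n$ on $G$, with $d\xi_n$ bounded in $\ell^2(E)$. Indeed, for such a sequence the $d\xi_n$ converge weakly. Conversely, given $\eta\in\cA$, choose $\xi_n$ with $d\xi_n\to d\eta$ and $\xi_n(1)=\eta(1)$, and truncate them. A product of two such sequences is another, so $\cA$ is an algebra.

\emph{Step 2: an ideal for each edge.} For $e\in E$, define
\[
\theta_e\colon\cA\to Z,\qquad\theta_e(\eta)=\pi\big(d(\chi_e\eta)\big).
\]
Its kernel $\mathfrak a_e=\{\eta\in\cA:\chi_e\eta\in\cA\}$ is an ideal of $\cA$. Let $q_e$ be the projection of $\ell^2(E)$ onto the edges with both ends in the support of $\chi_e$. Then $d(\chi_e\eta)=q_ed\eta+\eta(t(e))\delta_e$. As $\pi(d\eta)=0$, we get
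\begin{equation}\label{theta}
\theta_e(\eta)=(\pi q_e-q_e\pi)(d\eta)+\eta(t(e))\,\pi(\delta_e).
\end{equation}
Up to an operator of finite rank, $q_e$ multiplies each coordinate of $\ell^2(F)^S$ by $\chi_e$. So $\theta_e$ has finite rank, by Lemma \ref{finiterank}.

The commutative algebra $\cA/\mathfrak a_e$ therefore has finite dimension. It is a product of local algebras, indexed by the finite set $\cM_e$ of characters $\mu\colon\cA\to\CC$ that vanish on $\mathfrak a_e$. For $\mu\in\cM_e$, let $z_{e,\mu}\in Z$ be the image under $\theta_e$ of the corresponding idempotent. For any other character put $z_{e,\mu}=0$. The construction is equivariant, and
\begin{equation}\label{sum}
\sum_\mu z_{e,\mu}=\theta_e(1)=\pi(\delta_e).
\end{equation}

Fix a vertex $x$. The function $\sum_{o(e)=x}\chi_e-\sum_{t(e)=x}\chi_e$ is constant away from $x$, so it lies in $\cA$. Hence $\sum_{o(e)=x}\theta_e=\sum_{t(e)=x}\theta_e$. Evaluating on the idempotents of $\cA/\bigcap\mathfrak a_e$, where $e$ runs over the edges at $x$, we obtain
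\begin{equation}\label{flow}
\sum_{o(e)=x}z_{e,\mu}=\sum_{t(e)=x}z_{e,\mu}\qquad\text{for every character }\mu.
\end{equation}

\emph{Step 3: the stabiliser of $\mu\in\cM_e$ is elliptic.} The character $\mu$ factors through $\theta_e$, and $\mu(1)=1$. So by \eqref{theta} there is some $u\in\ell^2(E)$ with $\mu(\eta)=\eta(t(e))+\langle u,d\eta\rangle$ for all $\eta\in\cA$. Adding a finite path to $u$, we may write
\[
\mu(\eta)=\eta(1)+\langle u,d\eta\rangle.
\]
If $x\in F$ fixes $\mu$, then also $\mu(\eta)=\eta(x)+\langle xu,d\eta\rangle$. Let $[1,x]$ be the path from $1$ to $x$. The chain $[1,x]+xu-u$ pairs trivially with every $d\eta$, so it lies in $Z$. Applying $\iota$ gives $1\otimes(x-1)=-(x-1)\iota(u)$. It follows that any subgroup of $F$ fixing $\mu$ is elliptic.

\emph{Step 4: lifting cycles.} Let $Y$ be the graph with an edge $(e,\mu)$ from $(o(e),\mu)$ to $(t(e),\mu)$ whenever $\mu\in\cM_e$. It is a forest, on which $F$ acts freely with finitely many orbits of edges, and it maps equivariantly to the Cayley tree.

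Let $\zeta$ be a row of $p$, and let $\tilde\zeta(e,\mu)$ be the Hilbert space inner product of $\zeta$ with $z_{e,\mu}$. The entries of $\zeta$ are bounded operators, so $\tilde\zeta$ is square-summable on each orbit of edges. It is a cycle on $Y$ by \eqref{flow}, and it maps to $\zeta$ by \eqref{sum}. Thus $\zeta$ lies in the image of
\[
H_1\big(\cU(F)\otimes_{\CC F}C_*(Y)\big)=\bigoplus_QH_1(Q;\cU(F)),
\]
where $Q$ runs over the stabilisers of orbit representatives of the components of $Y$. These are elliptic by Step 3. Finally, $\zeta$ has entries in $\cD(F)$, and $\cU(F)$ is faithfully flat over $\cD(F)$. So $\zeta$ lies in the $\cD(F)$-span of the images of the $H_1(Q;\cD(Q))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
The images in the statement clearly lie in $K(H)$. Conversely, by Lemma \ref{descent}, each element of $K(H)$ is a multiple of the image of an element of $K(F)$, for some free subgroup $F\leqslant H$ of finite rank. Propositions \ref{free} and \ref{elliptic} now give the first assertion.

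Let $W_H\subseteq J(G)$ be the image of $H_1(H;\cD(H))$. It is a $\cD(H)$-space of dimension $r(H)$, consisting of the sums $\sum d_i\otimes(h_i-1)$ with $d_i\in\cD(H)$, $h_i\in H$ and $\sum d_i(h_i-1)=0$. The identity
\[
ghg^{-1}-1=g(h-1)+g(h-1)(g^{-1}-1)
\]
shows that $W_{gHg^{-1}}=gW_H$. Hence $W_{U\cap gVg^{-1}}\subseteq W_U\cap gW_V$, and Theorem \ref{linear} gives the inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Amenable groups have $\bt=0$. So if (1) holds, Theorem \ref{kernel} gives $r(H)=\bt(H)$ for every $H\leqslant G$, and (2) follows. If $P$ violates (1), then (2) fails for $V=P$ and $U\leqslant P$ free of rank two.

Now assume (1), and let $V$ be finitely generated and separable. Choose a descending chain of finite-index subgroups $G_n$ with intersection $V$. Let the rows of a matrix $v$ over $\cD(G)$ be the coordinates of a basis of $W_V\cong H_1(V;\cD(V))$, and put $p_n=p_{G_n}(v)$. By Proposition \ref{twist}, $p_n$ has entries in a division ring $\cD(G_n)$, so its trace is an integer.

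Clear denominators in $v$, and put $X_n=E_{G_n}(vv^*)$ and $X=E_V(vv^*)$. Then $p_nX_n=0$, so
\[
\|p_nX\|_2\leqslant\|X-X_n\|_2\to0.
\]
If $f_\varepsilon$ is the spectral projection of $X$ for $[0,\varepsilon)$, then $\|p_n\|_2\leqslant\varepsilon^{-1}\|p_nX\|_2+\|f_\varepsilon\|_2$. By Corollary \ref{disjoint}, $X$ has zero kernel, so $\|f_\varepsilon\|_2\to0$ as $\varepsilon\to0$. The traces of the $p_n$ therefore tend to zero, and $p_n=0$ for large $n$. For such $n$ the rows of $v$ are independent over $\cD(G_n)$. This makes $H_1(V;\cD(G_n))\to H_1(G_n;\cD(G_n))$ injective, and so $V$ is $L^2$-independent in $G_n$.
\end{proof}

\section{Virtually special groups}

It remains to verify condition (1) of Theorem \ref{main}, and membership of $\cC$, for the groups in Theorems \ref{special} and \ref{hierarchy}. Special groups embed in right-angled Artin groups. So finitely generated ones are residually torsion-free nilpotent, and virtually RFRS in the sense of Agol \cite{Ago08}. We need the following theorem, stated here for a chain complex with two terms.

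\begin{theorem}[Kielak {\cite[Theorem 5.2]{Kie20}}]\label{kielak}
Let $G$ be a finitely generated RFRS group, and let $A$ be a square matrix over $\Q G$ that is invertible over $\cD(G)$. There are a finite-index subgroup $G_1$ and a non-empty open set $O=-O\subseteq H^1(G_1;\R)$ such that $A$, regarded as a matrix over $\Q G_1$, is invertible over the Novikov ring of every $\varphi\in O$.
\end{theorem}

For an integral character with kernel $N$, the Novikov ring is the subring $\Q N((t))$ of $\cD(N)((t))$. The use of superlevel sets in the next proof is familiar from the theory of Bieri--Neumann--Strebel invariants.

\begin{proposition}\label{howson}
Let $G$ be finitely presented, virtually RFRS and Howson. Then no subgroup $P\leqslant G$ with $\bt(P)=0$ contains a free group of rank two.
\end{proposition}

\begin{proof}
Suppose that $g,h\in P$ freely generate a free group. Passing to a finite-index subgroup and to powers of $g$ and $h$, we may assume that $G$ is RFRS and that $g$ and $h$ are non-zero in $H_1(G;\Q)$. Let $X$ be the Cayley complex of a finite presentation whose generators include $g$ and $h$, and let $e_g,e_h$ be the corresponding edges at $1$. As $\bt(P)=0$, there is a chain $c\in\cD(G)\otimes_{\CC G}C_2(X)$ with
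\begin{equation}\label{line}
\partial c=(1-g)^{-1}e_g-(1-h)^{-1}e_h.
\end{equation}
We may solve this linear system over the division closure of $\Q G$. The coefficients of $c$ are then entries of the inverse of one matrix $A$ over $\Q G$.

Apply Theorem \ref{kielak} to $A$, and choose $n>0$ with $g^n,h^n\in G_1$. Since $O$ is open, it contains a multiple of an epimorphism $\varphi\colon G_1\to\Z$ that is non-zero on both $g^n$ and $h^n$. Put $N=\ker\varphi$ and $F=\langle g^n,h^n\rangle$. Choose a continuous map $f\colon X\to\R$ with $f(\gamma x)=f(x)+\varphi(\gamma)$ for $\gamma\in G_1$.

Expand \eqref{line} in Laurent series with respect to $\varphi$. Then $c$ becomes a possibly infinite chain on $X$, with only finitely many cells meeting each sublevel set of $f$. The right-hand side becomes a line $\ell$, made of the two rays from $1$, along $\langle g\rangle$ and along $\langle h\rangle$, on which $f$ tends to $+\infty$.

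Fix $R\in\R$. Let $c'$ be the part of $c$ on the cells that meet $f^{-1}(-\infty,R]$. Let $\ell'$ be a finite segment of $\ell$ outside whose interior $f>R$. The finite chain
\[
\ell'-\partial c'=\partial(c-c')-(\ell-\ell')
\]
lies in $f^{-1}(R,\infty)$ and has the same boundary as $\ell'$. So the two rays end in one component $K^+_R$ of $f^{-1}(R,\infty)$. Considering one ray at a time, we see that $\gamma K^+_R=K^+_{R+\varphi(\gamma)}$ for $\gamma=g^n$ and $\gamma=h^n$, and hence for all $\gamma\in F$. In particular $F\cap N$ preserves every $K^+_R$. The same argument for $-\varphi$ gives components $K^-_R$ of $f^{-1}(-\infty,R)$ that are preserved by $F\cap N$.

For large $R$, both $K^+_{-R}$ and $K^-_R$ contain $1$. Consider the graph whose vertices are the components of the open sets $f^{-1}(-R,\infty)$ and $f^{-1}(-\infty,R)$, and whose edges are the components of their intersection. It is a tree, because $X$ is simply connected. Hence $K^+_{-R}\cap K^-_R$ is connected. It therefore lies in one component of the smallest subcomplex containing $f^{-1}[-R,R]$. As $N$ acts cocompactly on this subcomplex, the stabiliser $B\leqslant N$ of that component is finitely generated, and it contains $F\cap N$.

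Thus $F\cap B=F\cap N$. This is a non-trivial normal subgroup of infinite index in $F$, so it is not finitely generated, contrary to the Howson property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
Let $G_0\leqslant G$ be a finite-index subgroup that is the fundamental group of a compact special cube complex. We first check that every finitely generated $H\leqslant G_0$ has a finite classifying space. Cutting along a hyperplane splits $G_0$ over a finitely generated subgroup, with vertex groups carried by compact special complexes with fewer edges. So $H$ is a finite graph of groups, whose vertex and edge groups are finitely generated by the Howson property. These have finite classifying spaces by induction on the number of edges, and hence so does $H$.

In particular $G$ is coherent. Fisher--Linton--S\'anchez-Peralta \cite[Corollary 1.4]{FLS26} show that a finitely generated coherent virtually special group is an iterated extension of a free group by cyclic or finite groups. So $G\in\cC$. Proposition \ref{howson} gives condition (1) of Theorem \ref{main}. Since $G$ is Howson and $\rchi=\bt$ on finitely generated subgroups, condition (2) is the required inequality.
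\end{proof}

For Theorem \ref{hierarchy} we quote two further results. Each is obtained one splitting at a time, and the properties concerned pass to finite-index overgroups, so the finite-index steps in a hierarchy make no difference.

\begin{theorem}\label{quoted}
Let $G$ be as in Theorem \ref{hierarchy}.
\begin{enumerate}
\item \textup{(Bigdely--Wise \cite{BW13})} Every finitely generated subgroup of $G$ is relatively quasi-convex.
\item \textup{(Wise \cite[Chapters 15 and 18]{Wis21})} The group $G$ is virtually the fundamental group of a special cube complex, not necessarily compact, and its relatively quasi-convex subgroups are separable.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{hierarchy}]
The hierarchy makes $G$ finitely presented. By Theorem \ref{quoted}, $G$ is virtually RFRS and its finitely generated subgroups are separable. An intersection of two relatively quasi-convex subgroups is relatively quasi-convex, and is finitely generated because all parabolic subgroups are \cite{Hru10}. So $G$ is Howson.

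Every finitely generated subgroup $H$ virtually has a finite classifying space, by induction up the hierarchy. Indeed, at a splitting, $H$ is a finite graph of finitely generated subgroups of conjugates of the vertex groups, with finitely generated free abelian edge groups. Separability provides a finite-index normal subgroup of $H$ that meets each vertex group inside any prescribed finite-index subgroup.

We next show that $G\in\cC$, in the manner of \cite{KL24}. Let $G_0$ be a residually torsion-free nilpotent normal subgroup of finite index, and let $N_1\geqslant N_2\geqslant\cdots$ be its rational lower central series. For an edge group $A$ of the hierarchy, the groups $A\cap N_k$ form a descending chain of direct summands of $A\cap G_0$ with trivial intersection. They are therefore eventually trivial. Fix $N=N_k$ meeting all the finitely many edge groups trivially. It is normal in $G$, and $G/N$ is virtually nilpotent.

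We claim that $N\cap H\in\cC$ for every group $H$ in the hierarchy. This property passes through the finite-index steps. At a splitting, $N\cap H$ acts on the Bass--Serre tree with trivial edge stabilisers. So it is the free product of a free group with conjugates of the intersections of $N$ with the vertex groups. As $\cC$ is closed under arbitrary free products \cite[Proposition 1.3]{KL24}, the claim follows by induction. Thus $N\in\cC$, and so $G\in\cC$.

Proposition \ref{howson} now gives condition (1) of Theorem \ref{main}. Condition (2) yields the Strengthened Hanna Neumann Conjecture, and the last assertion of that theorem shows that $G$ is $L^2$-Hall.
\end{proof}

\subsection{Examples}

Torsion cannot be allowed in these results. For $U=V=G=\Z/2*\Z/3$, the inequality would read $1/6\leqslant1/36$. Orderability, on which Mineyev's proof rests, is not needed. For instance, amalgamate the Hantzsche--Wendt group with a free group of rank two, along an infinite cyclic subgroup that is maximal cyclic in the free group. The result is relatively hyperbolic by \cite{Dah03} and is covered by Theorem \ref{hierarchy}, but it has cohomological dimension three and is not left-orderable.

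Theorem \ref{kernel} applies to every torsion-free three-manifold group, finitely generated or not, by \cite[Theorem 1.4]{KL24}. The fibre of a fibred hyperbolic three-manifold has $r=0$ and $\bt>0$, so the correction made there is necessary. We do not know whether Theorem \ref{main} holds for locally indicable groups outside $\cC$.

\end{document}
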